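\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{thm}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ind}{\textup{Ind}}

\title[Amenable groups covered by two cyclic subgroups]{Finitely generated amenable groups covered by the conjugates of two cyclic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a $2$-generated torsion-free elementary amenable group with an epimorphism onto $\Z$, in which any two nontrivial elements with the same image are conjugate.
The group is not virtually cyclic, yet every virtually cyclic subgroup is conjugate into one of two cyclic subgroups.
This answers a question of von Puttkamer and Wu in the negative, already for finitely generated groups.
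Our examples are (locally solvable)-by-cyclic, and can be made to contain any countable group that has a finite normal series with torsion-free abelian factors.
\end{abstract}

\maketitle

\section{Introduction.}

A group has property \emph{bCyc} if it is covered by the conjugates of finitely many cyclic subgroups, and property \emph{bVCyc} if it is covered by the conjugates of finitely many virtually cyclic subgroups.
It has property \emph{BVC} if it has finitely many virtually cyclic subgroups such that every virtually cyclic subgroup is conjugate into one of them.
For torsion-free groups the three properties coincide.
Property BVC says that the classifying space for the family of virtually cyclic subgroups has a model with finitely many orbits of vertices, and it has been the main tool in the study of the conjecture of Juan-Pineda and Leary on these spaces \cite{JPL}.

Groups with these properties that are not virtually cyclic do exist.
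The first examples are the countable groups with two conjugacy classes of Higman, Neumann and Neumann \cite{HNN}.
Finitely generated examples are much harder to find.
Guba \cite{Guba} built a noncyclic one in which every element is conjugate to a power of a fixed element, Osin \cite{Osin} built infinite ones with two conjugacy classes, and further examples appear in \cite{vPW1}.
These constructions rely on free constructions and small cancellation theory, which offer no control over amenability.

In the opposite direction, BVC forces a group to be virtually cyclic if the group is virtually solvable \cite{GW}, and the same holds for finitely generated linear groups \cite{vPW1}.
Residually finite groups are treated in \cite{BCEL}.
The conjecture of Juan-Pineda and Leary itself holds for elementary amenable groups \cite{KMN}.
After collecting the classes of finitely generated groups in which bVCyc implies virtually cyclic, von Puttkamer and Wu ask whether this implication holds for elementary amenable groups \cite[Remark 2.11]{vPW2}.
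We show that it fails in a strong form.

\begin{thm}\label{main}
Let $A$ be a countable group that has a finite normal series with torsion-free abelian factors.
Then $A$ embeds in a $2$-generated group $G=\langle a,t\rangle$ such that:
\begin{enumerate}
\item $G=N\rtimes\langle t\rangle$, where $t$ has infinite order, $1\neq a\in N$, and $N$ is torsion-free and locally solvable.
\item Every nontrivial element of $N$ is conjugate in $G$ to $a$.
\item For each $k\neq 0$, every element of $Nt^k$ is conjugate to $t^k$.
\end{enumerate}
\end{thm}

The group $G$ is torsion-free and elementary amenable, and it is the union of the conjugates of $\langle a\rangle$ and $\langle t\rangle$.
It is not cyclic, hence not virtually cyclic. This gives the answer to the question.

\begin{cor}\label{cor1}
There is a $2$-generated torsion-free elementary amenable group that has BVC, bVCyc and bCyc, and is not virtually cyclic.
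\end{cor}

Little room is left for improvement within this class.
By \cite{GW}, ``locally solvable'' cannot be replaced by ``solvable''.
A noncyclic group that maps onto $\Z$ is never covered by the conjugates of one cyclic subgroup.
Moreover, an infinite finitely generated elementary amenable group virtually maps onto $\Z$, so it has infinitely many conjugacy classes.
Our group has only the classes that its map onto $\Z$ forces, and Theorem \ref{main} may be viewed as the elementary amenable counterpart of Osin's theorem.
We do not decide whether an infinite finitely generated amenable group can have finitely many conjugacy classes.

Guba and Sapir conjectured that amenable groups of exponential growth have exponential conjugacy growth \cite[Conjecture 2.1]{GS}.
This holds for solvable groups \cite{BC}.
Our groups are torsion-free counterexamples.

\begin{cor}\label{cor2}
The group $G$ has exponential growth, and for $n\geq 1$ its ball of radius $n$ with respect to $\{a,t\}$ meets exactly $2n+2$ conjugacy classes.
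\end{cor}

We obtain $G$ as a limit of groups in which $t$ shifts an infinite stack of abelian layers, as in Hall's wreath powers \cite{Hall}.
At each step a bounded part of the stack is frozen and the group is changed far away from it.
Amenable groups have been built by limits of this general kind before, for instance in \cite{OOS} and \cite{HL}, where the kernels are locally finite.
Here unbounded torsion is forbidden, and it takes the place of no step in our argument: all conjugations are produced inside torsion-free solvable groups.
The main difficulty is part (3), which requires us to alter $t$ and then to choose the layers afresh.

\section{The construction.}

A \emph{layered group} is a group $N$ together with subgroups $N_j$ ($j\in\Z$), called \emph{layers}, such that:
\begin{enumerate}
\item Each $N_j$ is the additive group of a $\Q$-vector space.
\item $N_i$ normalizes $N_j$ whenever $i\geq j$.
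\item Each $x\in N$ is uniquely an ordered product $\cdots x_jx_{j+1}\cdots$ of \emph{components} $x_j\in N_j$, almost all of them trivial.
\end{enumerate}
We call $j$ the \emph{level} of $N_j$. We are free to renumber the levels by adding a constant.
The \emph{span} of $x\neq1$ is the difference between the highest and the lowest level of its nontrivial components, and $x$ is \emph{pure} if its span is $0$.
We write $N_{[p,q]}$, $N_{\geq p}$, $N_{<p}$, and so on, for the subgroups generated by the indicated layers.
Then $N=N_{<p}\rtimes N_{\geq p}$, and we denote the projection onto $N_{\geq p}$ by $\pi_p$.
A subgroup is \emph{bounded} if it lies in some $N_{[p,q]}$.
Bounded subgroups are solvable, and $N$ is torsion-free.
The layer $N_j$ is a $\Q[N_{>j}]$-module under conjugation, and we often write it additively.
A homomorphism of layered groups has \emph{degree} $d$ if it maps each layer of level $j$ into the layer of level $j+d$.

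Suppose that a subgroup $R\leq Q$ acts on a group $B$.
We denote by $\Ind_R^QB$ the restricted direct product of copies $qB$ of $B$ indexed by $qR\in Q/R$, with its natural action of $Q$.
We identify $B$ with the \emph{base copy} $1B$.
For a module $B$ this is the induced module.
If $Q$ and $B$ are layered, all levels of $B$ lie below those of $Q$, and $R$ preserves the layers of $B$, then $(\Ind_R^QB)\rtimes Q$ is layered.

Given a $\Q$-vector space $Y$ and nonzero \emph{reference vectors} $e_i\in Y$ ($i\in I$), the \emph{restricted tensor product} is the direct limit of the finite tensor products of copies of $Y$.
It is spanned by the tensors $\bigotimes_{i\in I}y_i$ with $y_i=e_i$ for almost all $i$.
If $W$ acts linearly on $Y$, then $\bigoplus_IW$ acts on it.

A \emph{tower of degree $k\geq1$} is a pair $(N,t)$, where $N$ is a layered group and $t$ is an automorphism of degree $k$ that maps layers onto layers.
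We compute in $N\rtimes\langle t\rangle$, with $\langle t\rangle$ infinite cyclic.
For a bounded subgroup $H\leq N$, let $H^+=\langle H,tHt^{-1}\rangle$.
An \emph{extension of $(N,t)$ over $H$} is a tower $(N',t')$ of the same degree, together with an injective homomorphism $\varphi\colon H^+\to N'$ with bounded image, such that:
$$\varphi(txt^{-1})=t'\varphi(x)t'^{-1}\qquad\text{for all }x\in H.$$
The extension is \emph{layered} if $\varphi$ is the restriction of a degree $0$ embedding of some $N_{[p,q]}$.
We usually suppress $\varphi$.

An extension over $H$, followed by an extension over a bounded subgroup containing $\varphi(H)$, is an extension over $H$.
An equation between words in $t$ and in elements of $N$ survives in every extension over $H$, as soon as $H$ contains a suitable finite set of conjugates of these elements by powers of $t$.
Whenever we perform several extensions in succession, we enlarge $H$ so that the equations obtained earlier survive.

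The theorem follows from three propositions.
In each of them, $(N,t)$ is a tower of degree $1$, $H\leq N$ is bounded, and $a,x\in H$ with $a\neq1$.

\begin{prop}\label{gen}
There is an extension $(N',t')$ over $H$ in which $x\in\langle a,t'\rangle$.
\end{prop}

\begin{prop}\label{ker}
If $x\neq1$, there is an extension $(N',t')$ over $H$ such that $x$ is conjugate to $a$ in $N'\rtimes\langle t'\rangle$.
\end{prop}

\begin{prop}\label{coset}
For each $k\geq1$, there is an extension $(N',t')$ over $H$ such that $xt'^k$ is conjugate to $t'^k$ in $N'\rtimes\langle t'\rangle$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $A\neq1$.
We first embed $A$ in a bounded layered group $E$, by induction on the length of the series.
Let $A_1$ be the last nontrivial term, and suppose that $A/A_1$ lies in a bounded layered group $Q$.
By the Krasner--Kaloujnine theorem \cite{KK}, $A$ embeds in $Y\rtimes(A/A_1)$, where $Y$ is the space of all functions $A/A_1\to A_1\otimes\Q$.
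So we may take $E=(\Ind_{A/A_1}^QY)\rtimes Q$.
Now take the restricted direct product of copies of $E$ indexed by $i\in\Z$, raising the levels of the $i$th copy by $i$.
Together with the shift, this is a tower $(N^{(0)},t_0)$ of degree $1$.
Let $H_0=A$, and fix $1\neq a\in A$.

We define towers $(N^{(s)},t_s)$ of degree $1$ and countable bounded subgroups $H_s\leq N^{(s)}$ inductively.
At stage $s$ we treat one pair $(x,k)$ with $x\in H_s$ and $k\geq0$.
If $k=0$ we apply Proposition \ref{gen}, and then Proposition \ref{ker} if $x\neq1$.
If $k\geq1$ we apply Proposition \ref{coset}.
This yields an extension $(N^{(s+1)},t_{s+1})$ over $H_s$.
Let $H_{s+1}$ be generated by $H_s$, its conjugates by $t_{s+1}^{\pm1}$, and finitely many elements that make the new equations survive.
Since each $H_s$ is countable, we can arrange that every pair is treated at some stage.

Let $N$ be the union of the chain $H_0\leq H_1\leq\cdots$.
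It is torsion-free and locally solvable.
For $x\in H_s$ we set $txt^{-1}=t_{s+1}xt_{s+1}^{-1}$.
By the definition of an extension, this does not depend on $s$ and defines an injective endomorphism of $N$.
It is surjective, since $t_{s+1}^{-1}H_st_{s+1}\leq H_{s+1}$.
All the equations that we obtained hold in $G=N\rtimes\langle t\rangle$.
Hence $G=\langle a,t\rangle$, part (2) holds, and part (3) holds for $k>0$.
The case $k<0$ follows by taking inverses.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The ball of radius $n$ meets precisely the classes of $1$, $a$ and $t^{\pm1},\dots,t^{\pm n}$.
Since $a$ is conjugate to $a^2$, the $2^n$ distinct elements $a^j$ with $0\leq j<2^n$ have length $O(n)$.
\end{proof}

Our towers will come from the following observation.
Let $F$ be a layered group with an endomorphism $\sigma$ of degree $-k$.
Form the direct limit of $F\xrightarrow{\sigma}F\xrightarrow{\sigma}\cdots$, raising the levels of the $n$th term by $nk$.
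The limit is layered, and $\sigma$ induces an automorphism of it.
Taking $t'$ to be the inverse of this automorphism, we get a tower of degree $k$, the \emph{tower of $(F,\sigma)$}.
An element of $F$ dies in this tower if and only if some power of $\sigma$ kills it.

\begin{lemma}\label{chain}
Let $E=E_{\geq p}$ be a layered group, let $R=E_{\geq p+k}$, and let $\sigma\colon R\to E$ be an injective homomorphism of degree $-k$.
Then $E$ has a degree $0$ embedding in a tower $(K,T)$ of degree $k$ such that $T^{-1}xT=\sigma(x)$ for all $x\in R$.
\end{lemma}

\begin{proof}
Write $E=B\rtimes R$ with $B=E_{<p+k}$, and let $B_n$ be a copy of $B$ with its levels lowered by $nk$.
We construct layered groups $F^0\leq F^1\leq\cdots$, copies $R_n\leq F^n$ of $R$, and injections $\sigma_n\colon F^n\to F^{n+1}$ of degree $-k$, each extending the previous one, such that:
$$F^{n+1}=(\Ind_{R_n}^{F^n}B_n)\rtimes F^n,\qquad R_{n+1}=\sigma_n(R_n).$$
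Here $R_n$ acts on $B_n$ as $R$ acts on $B$.
Start with $F^0=R_0=R$, $F^1=E$ and $\sigma_0=\sigma$.
Given $\sigma_{n-1}$, the formulas define $R_n$ and $F^{n+1}$.
We extend $\sigma_{n-1}$ to $\sigma_n$ by mapping the copy $qB_{n-1}$ onto the copy $\sigma_{n-1}(q)B_n$ in the natural way.
This is an injective homomorphism, because $\sigma_{n-1}$ induces an injection $F^{n-1}/R_{n-1}\to F^n/R_n$.
The tower of $(\bigcup F^n,\bigcup\sigma_n)$ is as required.
\end{proof}

\begin{lemma}\label{divide}
Let $(N,t)$ be a tower of degree $1$, let $H$ be bounded, and let $g\in H$ have positive span.
Then there is a layered extension over $H$ in which $g$ is conjugate to a nontrivial element of smaller span.
\end{lemma}

\begin{proof}
Renumber so that $H\leq N_{\geq0}$, and let $i$ be the lowest level of $g$.
Add the elements $t^{-j}gt^j$ ($0\leq j\leq i$) to $H$ and replace $g$ by the last of them.
Then $g=\ell z$ with $\ell\in N_0$ and $1\neq z\in N_{\geq1}$.
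Choose $m$ with $H^+\leq N_{[0,m]}$, let $R=N_{[1,m]}$, and consider the $\Q[R]$-module:
$$Y=(N_0\oplus\Q[R])\,/\,\Q[R]\cdot(\ell,\,z-1).$$
Since $z$ has infinite order, $r(z-1)=0$ implies $r=0$ in $\Q[R]$. So $N_0$ embeds in $Y$.
The class $u$ of $(0,1)$ satisfies $u-z\cdot u=\ell$.
Therefore $u^{-1}gu=z$ in $E=Y\rtimes R$.
Apply Lemma \ref{chain} to $E$ and the map $\sigma(x)=t^{-1}xt$ from $R$ to $N_{[0,m-1]}\leq E$.
\end{proof}

Next we describe the freest layered group that agrees with a given one on every $m+1$ consecutive levels.
Let $N$ be a layered group, and fix integers $m\geq1$ and $c$. For $j\leq c$ put:
$$W_j=N_{[j+1,\,\min(j+m,c)]}.$$
The \emph{envelope} $F$ is built from the top down.
Let $F_{>c}=1$.
Once $F_{>j}$ has been built and contains $W_j$, let:
$$F_j=\Ind_{W_j}^{F_{>j}}N_j,\qquad F_{\geq j}=F_j\rtimes F_{>j}.$$
This group contains $N_j\rtimes W_j$, hence $W_{j-1}$, and so the recursion continues.
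We identify $N_j$ with the base copy in $F_j$.
Note that $F_{\geq c-m}=N_{[c-m,c]}$.

Suppose that $(N,t)$ is a tower of degree $1$.
By the universal property of induced modules, applied from the top down, the maps $x\mapsto t^{-1}xt$ on the subgroups $N_j$ extend to an endomorphism $\sigma$ of $F$ of degree $-1$.
If $H^+\leq N_{[p,p+m]}$ and $p+m\leq c$, then every power of $\sigma$ is injective on $N_{[p,p+m]}\leq F$.
So the tower of $(F,\sigma)$ is a layered extension over $H$.

\begin{lemma}\label{pure}
Let $(N,t)$ be a tower of degree $1$, let $H$ be bounded, and let $g\in H$ have span $d\geq1$.
Then there is an extension $(N',t')$ over $H$ in which $\langle g,t'\rangle\cap N'$ contains a nontrivial element of span less than $d$.
\end{lemma}

\begin{proof}
Choose $m$ with $H^+\leq N_{[p,p+m]}$, so that $m\geq d$, and let $h=2m+1$.
Let $F$ be the envelope with $c=p+m+h$.
Both $g$ and $q=t^hgt^{-h}$ have copies in $F$, and $\sigma^h(q)=g$.
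Write $g=\ell z$, where $0\neq\ell\in N_j$ and $z\in N_{[j+1,j+d]}$.
Put $g'=qgq^{-1}$ and $z'=qzq^{-1}$.
Then $g,g'\in F_{[j,j+d]}$, so $[g,g']\in F_{[j,j+d-1]}$.

Suppose that $gg'=g'g$. Comparing the components of level $j$ gives:
$$\ell+zq\cdot\ell=q\cdot\ell+z'\cdot\ell.$$
The four terms are nonzero, and lie in the summands of $F_j$ indexed by $W_j$, $zqW_j$, $qW_j$ and $z'W_j$ respectively.
The map $\pi_{j+m+1}$ kills $W_j$ and $z$ but not $q$.
So the two middle cosets differ from $W_j$, and hence $z'\in W_j$.
In particular the top component $q\cdot z_{j+d}$ of $z'$ lies in the base copy $N_{j+d}$.
This is false, because the nontrivial element $q\in F_{\geq j+h}$ is not in $W_{j+d}$.

So $[g,g']\neq1$.
The same argument applies to $\sigma^n(g)$ and $\sigma^n(q)$ for each $n$.
Therefore $[g,g']$ survives in the tower of $(F,\sigma)$, where it is a word in $g$ and $t'$.
\end{proof}

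The next proof uses the shift on an infinite tensor product to exchange one vector for another. This device is familiar from the embezzlement of quantum states \cite{CLP}.

\begin{lemma}\label{move}
Let $(N,t)$ be a tower of degree $1$, let $H$ be bounded, and let $b,v\in H\cap N_0$ be nontrivial.
Then there are a layered extension $(N',t')$ over $H$ and an integer $h$ such that $v=(t'^hbt'^{-h})\,b\,(t'^hbt'^{-h})^{-1}$.
\end{lemma}

\begin{proof}
Choose $m\geq1$ with $H^+\leq N_{[p,p+m]}$, and let $c=p+m$ and $h=2m+1$.
Write $b_j=t^jbt^{-j}$ and $v_j=t^jvt^{-j}$.
We repeat the construction of the envelope with one change.
Whenever $j+h\leq c$, we let $F_j$ be the quotient of $\Ind_{W_j}^{F_{>j}}N_j$ by the submodule generated by:
$$b_{j+h}\cdot b_j-v_j.$$
We claim that $N_j$ still embeds in $F_j$.
Granting this, the recursion continues.
The endomorphism $\sigma$ is still defined, since it takes the relation of level $j$ to that of level $j-1$.
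The tower of $(F,\sigma)$ is then the required extension.

To prove the claim, assume it for all levels above $j$, where $j+h\leq c$.
Let $Q=F_{>j+m}$ and $B=F_{[j+1,j+m]}$.
Let $M\leq Q$ be generated by $W_{j+m}$ and the elements $b_i$ with $j+h<i\leq\min(j+h+m,c)$.
It acts on $B$ by conjugation.
For $j<i\leq j+m$, the defining relations of the module $F_i$ involve only elements of $B$ and of $M$.
So, working from the top down, we obtain a homomorphism
$$F_{>j}\to(\Ind_M^QB)\rtimes Q$$
that is the identity on $Q$ and sends each such $N_i$ identically into the base copy of $B$.

Let $s=b_{j+h}\neq1$.
As $\pi_{j+h}(M)\leq F_{>j+h}$, no nontrivial power of $s$ lies in $M$.
Thus the conjugates $s^nW_js^{-n}$ are sent into distinct copies of $B$.
It follows that $S=\langle W_j,s\rangle$ maps onto $W_j\wr\langle s\rangle$, with $W_j$ going identically to the coordinate $0$.

Let $X$ be the restricted tensor product of copies of $N_j$ indexed by $n\in\Z$, with reference vectors $v_j$ for $n\leq0$ and $b_j$ for $n>0$.
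The group $W_j\wr\langle s\rangle$ acts on $X$, with $s$ moving the factor $n$ to the factor $n+1$.
Placing $y$ in the factor $0$, define:
$$e(y)=\cdots\otimes v_j\otimes v_j\otimes y\otimes b_j\otimes b_j\otimes\cdots\qquad(y\in N_j).$$
The map $e$ is injective and $W_j$-equivariant, and $s\cdot e(b_j)=e(v_j)$.
Hence $e$ extends to a module map $F_j\to\Ind_S^{F_{>j}}X$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gen}]
Applying Lemma \ref{pure} repeatedly, we may assume that $\langle a,t\rangle$ contains a pure element.
After conjugating it by a power of $t$, we have $1\neq b\in\langle a,t\rangle\cap N_0$.
For each nontrivial component $x_j$ of $x$ in turn, apply Lemma \ref{move} to $b$ and $v=t^{-j}x_jt^j$.
These extensions are layered, so the elements involved remain pure.
In the end every component of $x$ lies in $\langle a,t'\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ker}]
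Applying Lemma \ref{divide} repeatedly, we may assume that $a$ and $x$ are conjugate to pure elements, and hence to elements of $N_0$.
Now apply Lemma \ref{move}.
\end{proof}

It remains to prove Proposition \ref{coset}. For this we work with towers of arbitrary degree.
Our first lemma passes from a tower whose automorphism imitates $t^L$ to one whose automorphism imitates $t$.

\begin{lemma}\label{cyclic}
Let $(N,t)$ be a tower of degree $k$, let $H\leq N$ be bounded, and let $(K,T)$ be a tower of degree $kL$.
Let $\varphi_0,\dots,\varphi_{L-1}\colon H^+\to K$ be injective homomorphisms with bounded images such that, for all $x\in H$:
$$\varphi_0(txt^{-1})=T\varphi_{L-1}(x)T^{-1},\qquad\varphi_i(txt^{-1})=\varphi_{i-1}(x)\quad(0<i<L).$$
Then there is an extension $(N',t')$ over $H$ such that the following hold for $x\in H$:
\begin{enumerate}
\item If $\varphi_{L-1}(x)\cdots\varphi_0(x)T$ is conjugate to $T$ by an element of $K$, then $xt'$ is conjugate to $t'$ by an element of $N'$.
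\item If each $\varphi_i(x)T$ is conjugate to $T$ by an element of $K$, then $xt'^L$ is conjugate to $t'^L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N'=K^L$, with layers $N'_j=\prod_{i=0}^{L-1}K_{j-ki}$. Let $\varphi=(\varphi_0,\dots,\varphi_{L-1})$, and define:
$$t'(y_0,\dots,y_{L-1})t'^{-1}=(Ty_{L-1}T^{-1},y_0,\dots,y_{L-2}).$$
This is an extension over $H$.
Part (2) holds because $t'^L$ acts as $T$ on each coordinate.
For part (1), choose $w\in K$ with $w=\varphi_{L-1}(x)\cdots\varphi_0(x)TwT^{-1}$.
Put $y_0=\varphi_0(x)TwT^{-1}$ and $y_i=\varphi_i(x)y_{i-1}$ for $0<i<L$.
Then $y_{L-1}=w$, so $y=(y_i)$ satisfies $y=\varphi(x)t'yt'^{-1}$.
That is, $y^{-1}\varphi(x)t'y=t'$.
\end{proof}

The next lemma says that in an envelope, suitable conjugates of the lower levels are in free position.

\begin{lemma}\label{free}
Let $F$ be an envelope, let $i\leq e\leq c$, and let $A\leq F$ be generated by $N_i,\dots,N_e$.
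Let $\Sigma\subset F_{>e}$ be a set whose elements lie in distinct left cosets of $W_e$.
Let $Z$ be a layered group, and let $\theta_q\colon qAq^{-1}\to Z$ $(q\in\Sigma)$ be homomorphisms of degree $0$.
Then the $\theta_q$ have a common extension to $S=\langle qAq^{-1}\mid q\in\Sigma\rangle$.
\end{lemma}

\begin{proof}
We use downward induction on $i$.
Let $A'$ and $S'$ be the corresponding groups for $i+1$, taken to be trivial if $i=e$, and let $\theta'\colon S'\to Z$ be the common extension, of degree $0$.
Then $S=Y\rtimes S'$, where $Y$ is the $S'$-submodule of $F_i$ generated by the summands $qN_i$ with $q\in\Sigma$.

The map $\pi_{e+1}$ sends $S'qW_i$ into $qW_e$.
So these summands lie in distinct $S'$-orbits.
Since $S'\leq F_{\leq e}$ and $W_i\cap F_{\leq e}\leq A'$, the stabilizer in $S'$ of the coset $qW_i$ is:
$$R_q=q(W_i\cap F_{\leq e})q^{-1}\leq qA'q^{-1}.$$
Hence $Y=\bigoplus_{q\in\Sigma}\Ind_{R_q}^{S'}(qN_i)$.
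Let $S'$ act on the layer $Z_i$ through $\theta'$.
The map $\theta_q\colon qN_i\to Z_i$ is $R_q$-equivariant, because $\theta'$ and $\theta_q$ agree on $R_q$.
So these maps extend to an $S'$-equivariant map $Y\to Z_i$.
Together with $\theta'$, it gives the required homomorphism.
\end{proof}

We fix some notation for the next lemma.
Let $(N,t)$ be a tower of degree $k$, let $1\neq x\in N_{[0,k-1]}$, let $m\geq k$, and choose $\lambda=kL\geq4m+2k$.
Let $F$ be the envelope with $c=\lambda+m-1$, and let:
$$C=F_{\geq\lambda}=N_{[\lambda,\lambda+m-1]}.$$
Define $v_j\in N_j$ for $0\leq j<\lambda$ by $t^ixt^{-i}=v_{ik}v_{ik+1}\cdots v_{ik+k-1}$.
Among any $k$ consecutive $v_j$, at least one is nontrivial.
In $F$, put:
$$y_j=v_jv_{j+1}\cdots v_{\lambda-1},\qquad D_j=\langle y_j,C\rangle.$$
Note that $\pi_i(D_j)=D_i$ for $j\leq i<\lambda$.

\begin{lemma}\label{pointer}
There is a level $j$ with $m\leq j<m+k$ such that $D_j\cap W_{j-1}=1$, and such that some homomorphism $\chi\colon D_j\to\Z$ satisfies $\chi(y_j)=1$ and $\chi(C)=0$.
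\end{lemma}

\begin{proof}
We first show that:
\begin{equation}\label{meet}
D_i\cap N_i=1\qquad\text{for }0\leq i<\lambda-2m-k.
\end{equation}
If $v_i$ is trivial, then $D_i\leq F_{>i}$ and this is clear. So assume otherwise.
Write $y=y_{i+1}=\beta\bar y$, where $\beta\in W_i$ and $\bar y=y_{i+m+1}$.
The element $\bar y\in F_{<\lambda}$ has a nontrivial component of level greater than $i+2m$, so $\bar y\notin W_{i+m}$.

Let $\Sigma=C\sqcup C\bar y^{-1}$.
Suppose that $q,q'\in\Sigma$ and $q^{-1}q'\in W_{i+m}$.
Applying $\pi_\lambda$ shows that $q$ and $q'$ have the same factor from $C$.
Then $q^{-1}q'\in\{1,\bar y^{\pm1}\}$, and so $q=q'$.
Therefore Lemma \ref{free} applies with $A=W_i$ and $e=i+m$.
It gives a homomorphism from $S_0=\langle qW_iq^{-1}\mid q\in\Sigma\rangle$ to $\bigoplus_\Sigma W_i$ that sends $q\alpha q^{-1}$ to $\alpha$ in the coordinate $q$.
This map is $C$-equivariant, so it extends to $S=S_0\rtimes C\to(\bigoplus_\Sigma W_i)\rtimes C$.

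Consequently $S$ acts on the restricted tensor product $X$ of copies of $N_i$ indexed by $\Sigma$, with reference vectors $v_i$ on $C$ and $\beta^{-1}\cdot v_i$ on $C\bar y^{-1}$.
The tensor $u$ of all the reference vectors is fixed by $C$.
For $w\in N_i$, let $u_1(w)$ be obtained from $u$ by putting $w$ in the factor $1$.
Let $u_2(w)$ be obtained from $u$ by putting $\beta^{-1}\cdot w$ in the factor $\bar y^{-1}$.
For $\alpha\in W_i$ we have $y^{-1}\alpha y=\bar y^{-1}(\beta^{-1}\alpha\beta)\bar y\in S$, and:
$$\alpha\cdot u_1(w)=u_1(\alpha\cdot w),\qquad(y^{-1}\alpha y)\cdot u_2(w)=u_2(\alpha\cdot w).$$
So the map
$$f\colon N_i\to X'=\Ind_S^{F_{>i}}X,\qquad f(w)=u_1(w)-y\cdot u_2(w),$$
is $W_i$-equivariant.
We have $y\notin S$, since $\pi_{i+m+1}(S)=C$ and $\bar y\notin C$. Hence $f$ is injective.

Extend $f$ to a homomorphism $F_{\geq i}\to X'\rtimes F_{>i}$ that is the identity on $F_{>i}$.
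Since $f(v_i)=u-y\cdot u$, it sends $y_i=v_iy$ to $uyu^{-1}$.
As $u$ commutes with $C$, the image of $D_i$ is $uD_{i+1}u^{-1}$, which meets $X'$ trivially.
This proves \eqref{meet}.

Now choose $j$ with $m\leq j<m+k$ and $v_j$ nontrivial.
Then \eqref{meet} holds for all $0\leq i\leq j+m$.
Suppose that $D_j\cap W_{j-1}$ or $D_{j+1}\cap W_j$ contains a nontrivial element, and let $i$ be its highest level.
Its image under $\pi_i$ is a nontrivial element of $D_i\cap N_i$, contradicting \eqref{meet}.
So both intersections are trivial.

In particular the summands $dN_j$ of $F_j$, for $d\in D_{j+1}$, are distinct. Let $Y$ be their sum.
A linear functional on $N_j$ taking the value $1$ at $v_j$ extends to a $D_{j+1}$-invariant functional on $Y$.
This defines a homomorphism $Y\rtimes D_{j+1}\to\Q$ that vanishes on $D_{j+1}$.
Its restriction to $D_j$ is the required $\chi$.
\end{proof}

\begin{lemma}\label{twist}
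Let $(N,t)$ be a tower of any degree $k$, let $H$ be bounded, and let $x\in H$.
Then there is an extension $(N',t')$ over $H$ in which $xt'$ is conjugate to $t'$ by an element of $N'$.
\end{lemma}

\begin{proof}
Renumber so that $H\leq N_{\geq0}$.
Suppose that $x=x'z$, where $z$ is the top component of $x$ and has level at least $k$.
Conjugating $xt$ by $t^{-1}zt\in N_{\geq0}$ gives $(t^{-1}zt)x't$.
The element $(t^{-1}zt)x'$ lies in $N_{\geq0}$, and all its levels are below that of $z$.
Repeating this, and adding the conjugating elements to $H$, we may assume that $x\in N_{[0,k-1]}$.
We may also assume that $x\neq1$.

Choose $m\geq k$ with $H^+\leq N_{[0,m]}$.
We use the notation introduced before Lemma \ref{pointer}, and take $j$ and $\chi$ from that lemma. Let:
$$P=F_{\geq0},\qquad V=y_0\in P,\qquad C_0=N_{[0,m-1]}\leq P.$$
Let $B$ be a copy of $F_{[0,\lambda-1]}$ with its levels lowered by $\lambda$.
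Conjugation by $t^{-L}$ identifies $C$ with $C_0$, and through it we let $C_0$ act on $B$.
This gives an isomorphism of degree $-\lambda$:
$$\sigma\colon P=F_{[0,\lambda-1]}\rtimes C\to B\rtimes C_0.$$

Our first step is to embed $B$, equivariantly for $C_0$, in a layered group $B^+$ with levels in $[-\lambda,-1]$ on which $P$ acts preserving the layers, and to find $U\in B^+$ such that in $B^+\rtimes P$:
\begin{equation}\label{U}
U\text{ commutes with }C,\qquad\sigma(V)\,VUV^{-1}=U.
\end{equation}
Let $A\leq P$ be generated by $N_0,\dots,N_{j-1}$. It contains $C_0$, and $V=\beta y_j$ with $\beta\in A$.
Since $D_j\cap W_{j-1}=1$, Lemma \ref{free} applies with $\Sigma=D_j$.
It gives a homomorphism from $\langle dAd^{-1}\mid d\in D_j\rangle$ to $\bigoplus_\Z A$ that sends $d\alpha d^{-1}$ to $\alpha$ in the coordinate $\chi(d)$.
By equivariance, this extends to a homomorphism
$$\theta\colon S=\langle A,D_j\rangle\to A\wr\Z,$$
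under which $d\in D_j$ becomes the shift by $\chi(d)$.
Thus $\theta(C)=1$, and $\theta(V)$ is the shift by $1$ followed by $\beta$ in the coordinate $0$.

Let $B'=\Ind_{C_0}^AB$.
The full direct product $(B')^\Z$ is layered, as its levels are bounded, and $S$ acts on it through $\theta$.
Let $B^+=\Ind_S^P(B')^\Z$.
We embed $B\leq B'$ in the coordinate $0$ of the base copy.
Let $U\in(B')^\Z$ be equal to $\sigma(V)$ in the coordinates $n\geq0$ and trivial in the others.
Then $U$ commutes with $C$, while $VUV^{-1}$ is equal to $\sigma(V)$ in the coordinates $n\geq1$ and trivial in the others.
So \eqref{U} holds.

Now apply Lemma \ref{chain} to $E=B^+\rtimes P$ and $\sigma\colon P\to E$.
We obtain a tower $(K,T_0)$ of degree $\lambda$ that contains $E$, with $T_0^{-1}gT_0=\sigma(g)$ for $g\in P$.
Put $T=UT_0$.
For $g\in C_0$, the element $T_0gT_0^{-1}$ is $t^Lgt^{-L}\in C$. So by \eqref{U}:
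\begin{equation}\label{T1}
TgT^{-1}=t^Lgt^{-L}\qquad(g\in C_0).
\end{equation}
Also by \eqref{U}:
\begin{equation}\label{T2}
\sigma(V)\,VT\,\sigma(V)^{-1}=\sigma(V)\,VUV^{-1}\,T_0=UT_0=T.
\end{equation}

Conjugation by $T$ need not permute the layers of $K$, so we choose new ones.
Since $U\in K_{\geq-\lambda}$, we have $TK_{i-\lambda}T^{-1}=K_i$ for all $i\leq-\lambda$.
Therefore
$$K'_i=T^nK_{i-n\lambda}T^{-n}$$
is independent of $n$ for large $n$.
The subgroups $K_{\leq i}$ are normal in $K$, so $TK_{\leq i}T^{-1}=K_{\leq i+\lambda}$.
Hence $K$ is the increasing union of the subgroups $T^nK_{\leq-\lambda}T^{-n}$, each of which is layered by the $K'_i$ that it contains.
So the $K'_i$ make $(K,T)$ a tower of degree $\lambda$.
Conjugation by $T^{-1}$ preserves boundedness for the old layers, and a high power of it carries any bounded subgroup into $K_{\leq-\lambda}$, where the old and new layers agree.
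Thus bounded subgroups remain bounded.

Finally, for $0\leq i<L$ define $\varphi_i\colon H^+\to P\leq K$ by:
$$\varphi_i(g)=t^{L-1-i}gt^{-(L-1-i)}.$$
These are injective homomorphisms, because each of the conjugates of $H^+$ that occur lies in $m+1$ consecutive levels between $0$ and $c$.
We have $H\leq N_{[0,m-k]}\leq C_0$, so by \eqref{T1} they satisfy the hypotheses of Lemma \ref{cyclic}.
Moreover $\varphi_{L-1}(x)\cdots\varphi_0(x)=V$.
We conclude by \eqref{T2} and part (1) of Lemma \ref{cyclic}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{coset}]
The pair $(N,t^k)$ is a tower of degree $k$.
Let $H_1$ be generated by the subgroups $t^{-i}H^+t^i$ for $0\leq i<k$.
Apply Lemma \ref{twist} successively to the $k$ elements $t^{-i}xt^i$.
This gives an extension $(K,T)$ of $(N,t^k)$ over $H_1$, with embedding $\psi$, in which each $\psi(t^{-i}xt^i)T$ is conjugate to $T$ by an element of $K$.
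The maps $\varphi_i(g)=\psi(t^{-i}gt^i)$ on $H^+$ satisfy the hypotheses of Lemma \ref{cyclic} for the degree $1$ tower $(N,t)$, with $L=k$.
Part (2) of that lemma completes the proof.
\end{proof}

\end{document}
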